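\documentclass[12pt,a4paper]{article}

\usepackage{amsthm,amssymb,amsmath}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cW}{{\cal W}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\rank}{{\rm rank}\,}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Convex optimization and the Lebesgue multiplicity \\ of substitutions of constant length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which integers occur as the multiplicity of the Lebesgue component in the spectrum of a primitive substitution of constant length. We prove that this multiplicity is never equal to one. The proof treats the spectral density as an invariant linear functional on the cone of positive semidefinite matrices and identifies it with the solution of a convex optimization problem. We also show that the multiplicity need not be even. Every odd number from $43$ on is attained, as is every even number, by a substitution whose remaining spectrum is discrete.
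\end{abstract}

\section{Introduction}

Let $\zeta$ be a substitution of length $q\ge 2$ on a finite alphabet $\cA$, that is, a map sending each letter $a$ to a word $\zeta(a)_0\cdots\zeta(a)_{q-1}$. We assume that $\zeta$ is primitive: for some $n$, every word $\zeta^n(a)$ contains all letters. Let $X\subset\cA^{\Z}$ consist of the sequences all of whose subwords occur in the words $\zeta^n(a)$. The left shift $T$ on $X$ has a unique invariant probability measure $\mu$, and defines a unitary operator on $L^2(X,\mu)$. The absolutely continuous part of this operator has Lebesgue spectrum of some constant finite multiplicity $m(\zeta)\ge 0$, which we call the {\em Lebesgue multiplicity} of~$\zeta$. For the Thue--Morse substitution it is $0$, and for the Rudin--Shapiro substitution it is $2$. Can it be $1$? Can it be odd at all? We show that the first answer is no and the second is yes.

Our approach to the first question shares a lifting and the notion of an invariant functional with the work of Protasov and Jungers on Lyapunov exponents~\cite{PJ}. They lift matrices to the maps $Y\mapsto AYA^*$ of the positive semidefinite cone and measure growth by positive homogeneous functionals on a cone. The functionals are chosen so that the resulting problems are convex, and an {\em invariant} functional gives the exact growth rate. For a substitution, the spectral density is an invariant linear functional for the lifted cocycle. A priori it is only an integrable function on the circle. We show that, on an irreducible block, it is the optimal point of a determinant maximization problem with rational data. This forces it to be a rational function, and a rational density of rank one is excluded by comparing leading coefficients.

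Section~\ref{s-density} expresses $m(\zeta)$ through the spectral density. In Section~\ref{s-cone} we set up the convex problem and prove that the density solves it. Theorem~\ref{th1} in Section~\ref{s-one} states that $m(\zeta)\ne1$. Section~\ref{s-odd}, which is independent of Sections~\ref{s-cone} and~\ref{s-one}, contains the construction of odd multiplicities (Theorem~\ref{th2}). Two classical examples are discussed in Section~\ref{s-ex}.

The question of a Lebesgue component of multiplicity one is a weak form of Banach's problem on simple Lebesgue spectrum. Mathew and Nadkarni~\cite{MN} constructed an automorphism with a Lebesgue component of multiplicity two, and Queff\'elec~\cite{Q1,Q2} found the same for the Rudin--Shapiro substitution. All even multiplicities were obtained for ergodic automorphisms by Ageev~\cite{A} and Lema\'nczyk~\cite{L}. Further substitutions with a Lebesgue component come from real and complex Hadamard matrices~\cite{Q1,F,CGS,FM}. In all the substitution examples known to us the multiplicity is even. For Morse cocycles, Guenais~\cite{G} related multiplicity one to the existence of flat polynomials.

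The known general results decide, under various conditions, whether $m(\zeta)=0$. Queff\'elec~\cite{Q2} described the maximal spectral type, and Bartlett~\cite{B} made this description algorithmic. Berlinkov and Solomyak~\cite{BS} proved that $m(\zeta)>0$ requires an eigenvalue of modulus $\sqrt q$ of the substitution matrix. Criteria in terms of Lyapunov exponents were given in~\cite{BGM,BuS}. None of these excludes a particular positive value of $m(\zeta)$. The present paper adds two things: 1) the value $1$ is impossible, for every alphabet and every length; 2) all sufficiently large integers, odd ones included, are possible. We do not decide the odd values from $3$ to $41$, and Theorem~\ref{th1} makes no claim about general automorphisms.

\section{Substitutions of constant length: the spectral density}\label{s-density}

If $X$ is finite, then $m(\zeta)=0$. So we assume that $X$ is infinite, and use the recognizability theorem.
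\smallskip

\noindent\textbf{Theorem A}~\cite{M}. {\em For each $n$, every $x\in X$ has a unique representation $x=T^w\zeta^n(y)$ with $y\in X$ and $0\le w<q^n$.}
\smallskip

By unique ergodicity, $w$ is uniformly distributed and is independent of $y$, whose law is~$\mu$. We identify a vector $f\in\C^{\cA}$ with the function $x\mapsto f(x_0)$. Its squared $L^2$ norm is $f^*Df$, where $D$ is the diagonal matrix of letter frequencies. Define
$$
(R_jf)(a)=f\bigl(\zeta(a)_j\bigr),\qquad M(z)=\sum_{j=0}^{q-1}R_jz^j,
$$
$$
M_n(z)=M(z^{q^{n-1}})\cdots M(z^q)M(z)=\sum_{w=0}^{q^n-1}R_{n,w}\,z^w .
$$
Then $(R_{n,w}f)(a)=f(\zeta^n(a)_w)$. In particular,
\begin{equation}\label{bounded}
\|R_{n,w}f\|_\infty\le\|f\|_\infty\qquad\mbox{for all } n,w .
\end{equation}

Let $F_n$ be the space of functions of $(w,y_0)$. It is the orthogonal sum of $q^n$ copies of $\C^{\cA}$, with squared norm $q^{-n}\sum_wf_w^*Df_w$. A vector $f\in F_0=\C^{\cA}$ is represented in $F_n$ by $(R_{n,w}f)_w$. The spaces $F_n$ increase. Their union is dense, because a function of $x_{-i},\ldots,x_i$ agrees with an element of $F_n$ outside a set of measure at most $2i/q^n$.

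Let $\Sigma$ be the matrix measure on the unit circle defined by
$$
\int z^i\,f^*d\Sigma(z)\,g=\int_X\overline{f(x_0)}\,g(x_{-i})\,d\mu ,\qquad i\in\Z .
$$
The {\em spectral density} $H(z)\succeq0$ is the density of its absolutely continuous part with respect to normalized Lebesgue measure.

Put $f^{(n)}(x)=f(y_0)$ if $w=0$, and $f^{(n)}(x)=0$ otherwise. The spectral matrix of the functions $f^{(n)}$ is $q^{-n}$ times the lift of $\Sigma$ under $z\mapsto z^{q^n}$, so its density is $q^{-n}H(z^{q^n})$. Since $f=\sum_w(R_{n,w}f)^{(n)}\circ T^{-w}$, we obtain the standard renormalization identity (cf.~\cite{Q2,BGM})
\begin{equation}\label{ren}
H(z)=q^{-n}M_n(z)^*H(z^{q^n})M_n(z)\qquad\mbox{a.e.}
\end{equation}

\begin{lemma}\label{l-rank}
The rank of $H(z)$ is constant almost everywhere. The absolutely continuous part of the spectrum is Lebesgue, and $m(\zeta)=\rank H$.
\end{lemma}
\begin{proof}
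By~(\ref{ren}), $\rank H(z)\le\rank H(z^q)$. The two sides have the same integral, so they are equal a.e., and they are constant because $z\mapsto z^q$ is ergodic. The closed invariant subspace generated by $F_n$ is generated by the functions $f^{(n)}$. Its absolutely continuous part therefore has multiplicity $\rank H(z^{q^n})$ at~$z$. These subspaces increase and have dense union.
\end{proof}

Let $E_{ac}\subset\C^{\cA}$ be the subspace of vectors whose spectral measure is absolutely continuous.

\begin{lemma}\label{l-ac}
The subspace $E_{ac}$ is invariant under all $R_j$. If $m(\zeta)>0$, then $E_{ac}\ne\{0\}$.
\end{lemma}
\begin{proof}
Let $\Pi$ and $\Pi_n$ be the orthogonal projections onto the absolutely continuous subspace and onto $F_n$. Let $P$ be the compression of $\Pi$ to $F_0$. Then $0\le P\le I$ for the scalar product $\langle\cdot,\cdot\rangle$ of $F_0$, and $E_{ac}=\ker(I-P)$. The function $H(z^{q^n})$ has no Fourier coefficients of index $0<|i|<q^n$. Hence the compression of $\Pi$ to $F_n$ is block diagonal, with all blocks equal to $P$. For $f\in F_0$ this gives
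$$
\|\Pi f\|^2=q^{-n}\sum_w\langle PR_{n,w}f,R_{n,w}f\rangle,\qquad
\|\Pi_n\Pi f\|^2=q^{-n}\sum_w\langle P^2R_{n,w}f,R_{n,w}f\rangle .
$$
If $f\in E_{ac}$, the first sum for $n=1$ equals $\|f\|^2=q^{-1}\sum_j\|R_jf\|^2$. So $R_jf\in E_{ac}$ for all~$j$.

If $E_{ac}=\{0\}$, then $P\le C(P-P^2)$ for some $C$. Thus $\|\Pi f\|^2\le C(\|\Pi f\|^2-\|\Pi_n\Pi f\|^2)$, which tends to zero. Hence $H=0$.
\end{proof}

\section{The invariant functional on the semidefinite cone}\label{s-cone}

Assume $m(\zeta)>0$, and fix a minimal nonzero subspace $E\subset E_{ac}$ invariant under all $R_j$. In this section and the next one, $R_j$, $M$, $H$ and $D$ denote the restrictions of these operators and forms to $E$, written in some basis. Identity~(\ref{ren}) still holds. Moreover, $\int H=D\succ0$, since $E\subset E_{ac}$.

\subsection{Existence and uniqueness}

We lift $M(z)$ to the map $Y\mapsto M(z)YM(z)^*$ of the positive semidefinite cone. A matrix $K\succeq0$ defines the functional $Y\mapsto\tr(YK)$ on this cone.

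\begin{definition}
An integrable function $K(z)\succeq0$ is an invariant functional if
\begin{equation}\label{inv}
K(z)=q^{-1}M(z)^*K(z^q)M(z)\qquad\mbox{a.e.}
\end{equation}
\end{definition}

In other words, the lifted cocycle multiplies the functional by exactly $q$. By~(\ref{ren}), $H$ is an invariant functional. The next lemma provides a normalization. Together with Lemma~\ref{l-ac}, it is a variant of a part of Queff\'elec's theory~\cite{Q2}, see also~\cite{BS}.

\begin{lemma}\label{l-G}
There is a constant matrix $G\succ0$ such that $\tr(GH(z))=1$ a.e.
\end{lemma}
\begin{proof}
The averaged lifting $Y\mapsto q^{-1}\sum_jR_jYR_j^*$ preserves the compact convex set $\{Y\succeq0:\ \tr(YD)=1\}$. Let $G$ be a fixed point. Its range is invariant under all $R_j$, so $G\succ0$ by the minimality of $E$.

Put $h=\tr(GH)$. The mean of $M(z)GM(z)^*$ over the $q$ roots of $z^q=u$ is $\sum_jR_jGR_j^*=qG$. By~(\ref{ren}), the mean of $h$ over these roots is $h(u)$. Therefore $\widehat h(qi)=\widehat h(i)$ for all $i$. By the Riemann--Lebesgue lemma $h$ is constant, and its integral is $\tr(GD)=1$.
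\end{proof}

\begin{lemma}\label{l-unique}
If $K$ is an invariant functional and $\tr(GK)=1$ a.e., then $K=H$ a.e.
\end{lemma}
\begin{proof}
Let $c$ be the largest number such that $\int K-cD\succeq0$, and let $J_i$ be the Fourier coefficients of $K-cH$. Equation~(\ref{inv}) gives
\begin{equation}\label{rec}
J_i=q^{-1}\sum_{b-a+qi'=i}R_a^*J_{i'}R_b,\qquad 0\le a,b<q .
\end{equation}
For $i=0$ this reads $J_0=q^{-1}\sum_aR_a^*J_0R_a$. So the kernel of $J_0\succeq0$ is invariant under all $R_a$. It is nonzero by the choice of $c$, whence $J_0=0$. For $i=1$ we then get $J_1=q^{-1}R_{q-1}^*J_1R_0$. Iterating and using~(\ref{bounded}), we find $J_1=0$. For $i\ge2$ the sum in~(\ref{rec}) involves only $0\le i'<i$. Hence $J_i=0$ for all $i\ge0$, and $J_{-i}=J_i^*=0$. Thus $K=cH$, and the normalization gives $c=1$.
\end{proof}

\subsection{The convex problem}

We first make the cocycle invertible. Below, the adjoint of a rational matrix function means the rational function that agrees with the adjoint on the circle. We use the following observation twice.
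\smallskip

\noindent$(*)$ {\em Let a measurable function $\Phi(z^q)$ satisfy a.e.\ a linear relation, possibly inhomogeneous, with coefficients in $\C(z)$. Write each coefficient as $\sum_{j=0}^{q-1}z^jc_j(z^q)$ with $c_j\in\C(z)$. Then for each $j$ the function $\Phi(z)$ satisfies the relation with coefficients $c_j(z)$.}
\smallskip

\noindent To see this, multiply $z$ by the $q$-th roots of unity and take a discrete Fourier transform.

Let $N$ be the $\C(z)$-space of rational vectors $v(z)$ with $H(z)v(z)=0$ a.e., and let $r\ge1$ be its codimension. Choose a rational matrix $\pi(z)$ with $r$ rows and kernel $N$. Then $H=\pi^*\tilde H\pi$ for a measurable $r\times r$ matrix $\tilde H(z)\succeq0$. By~(\ref{ren}), $v\in N$ if and only if $H(z^q)M(z)v(z)=0$ a.e. By $(*)$, this is equivalent to $\pi(z^q)M(z)v(z)=0$. So $\pi(z^q)M(z)$ and $\pi(z)$ have the same kernel, and there is $\tilde M\in GL_r(\C(z))$ such that
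\begin{equation}\label{quot}
\pi(z^q)M(z)=\tilde M(z)\pi(z),\qquad \tilde H(z)=q^{-1}\tilde M(z)^*\tilde H(z^q)\tilde M(z)\quad\mbox{a.e.}
\end{equation}

Now we collect all rational linear constraints on $\tilde H$. Let $\cW$ be the $\C(z)$-space of pairs $(Y,\lambda)$, where $Y$ is a rational $r\times r$ matrix and $\lambda$ is a rational function, such that $\tr(Y\tilde H)=\lambda$ a.e. Choose a basis $(Y_i,\lambda_i)$ of $\cW$ and put
$$
\cK_z=\bigl\{\,K\succeq0\ \bigl|\ \tr(Y_i(z)K)=\lambda_i(z)\ \mbox{ for all } i\,\bigr\}.
$$
A change of basis affects only finitely many $z$. In the rest of this subsection we discard finite sets of $z$ without further mention.

The family $\cK_z$ is semialgebraic. The set $\cK_z$ contains $\tilde H(z)$ for a.e.\ $z$, so it is nonempty. By Lemma~\ref{l-G}, $(\pi G\pi^*,1)\in\cW$. Since $\pi G\pi^*\succ0$, the convex set $\cK_z$ is compact.

Let $\rho(z)$ be the largest rank of an element of $\cK_z$. By convexity, all elements of that rank have the same kernel, and every element of $\cK_z$ vanishes on it. Let $\det_+K$ be the determinant of the form induced by $K$ on the quotient by this kernel. Consider the problem
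\begin{equation}\label{sdp}
\log\det\nolimits_+K\ \to\ \max,\qquad K\in\cK_z .
\end{equation}
This is the analytic centering problem of semidefinite programming~\cite{VBW}. The objective is strictly concave where it is finite, so there is a unique solution $\tilde K(z)$. It does not depend on the basis of the quotient. It maximizes the product of the nonzero eigenvalues among the elements of rank $\rho(z)$. Hence it is semialgebraic in $z$, by the Tarski--Seidenberg theorem~\cite{BCR}.

\begin{proposition}\label{p-sdp}
For almost every $z$, the matrix $\tilde H(z)$ is the solution of problem~(\ref{sdp}).
\end{proposition}
\begin{proof}
Consider the space of rational constraints on the function $\tilde H(z^q)$. By $(*)$, it is spanned by the pairs $(Y_i(z^q),\lambda_i(z^q))$. By~(\ref{quot}) and the invertibility of $\tilde M$, it is also spanned by the pairs $(q^{-1}\tilde M(z)Y_i(z)\tilde M(z)^*,\lambda_i(z))$. Therefore
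$$
\cK_z=q^{-1}\tilde M(z)^*\,\cK_{z^q}\,\tilde M(z).
$$
An invertible congruence changes the objective in~(\ref{sdp}) by an additive constant, so
\begin{equation}\label{Kinv}
\tilde K(z)=q^{-1}\tilde M(z)^*\tilde K(z^q)\tilde M(z).
\end{equation}
Thus $K=\pi^*\tilde K\pi$ satisfies~(\ref{inv}). Also $\tr(GK)=1$, and so $K$ is bounded. Lemma~\ref{l-unique} gives $K=H$ a.e.
\end{proof}

The next step adapts the classical argument that an algebraic Mahler function is rational~\cite{N}.

\begin{proposition}\label{p-rat}
The density $H$ on $E$ agrees a.e.\ with a rational function of $z$.
\end{proposition}
\begin{proof}
It suffices to prove this for $\tilde K$. Being semialgebraic, $\tilde K$ agrees on some arc with a holomorphic matrix function whose entries are algebraic over $\C(z)$. For large $n$ the map $z\mapsto z^{q^n}$ takes this arc onto the circle. Iterating~(\ref{Kinv}) and using the invertibility of $\tilde M$, we see that $\tilde K$ agrees with a meromorphic algebraic germ near every point of the circle. These germs glue to a single-valued algebraic function on an annulus around the circle. We denote it again by $\tilde K$.

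Let $B$ be the finite set of points of $\C\setminus\{0\}$ at which some branch of $\tilde K$ is ramified. Let $u\in B$ and $z_0^q=u$. Take a path from the circle to $u$ that leads to a ramified branch. If we first go around the unit circle several times, the branch does not change. With a suitable number of turns, the lift of the path under $z\mapsto z^q$ ends at $z_0$. So some branch of $\tilde K(z^q)$ is ramified at $z_0$, and $z_0\in B$ by~(\ref{Kinv}). Thus $|B|\ge q|B|$, and $B$ is empty.

Consequently $\tilde K$ continues along every path in $\C\setminus\{0\}$, and its monodromy along the circle is trivial. A single-valued algebraic function is rational.
\end{proof}

\section{The Lebesgue component of multiplicity one}\label{s-one}

We can now answer the first question. The last step uses the extreme coefficients of a Riesz product, an idea familiar from the singularity proofs for rank one transformations~\cite{KR}.

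\begin{theorem}\label{th1}
For every primitive substitution $\zeta$ of constant length we have $m(\zeta)\ne1$.
\end{theorem}
\begin{proof}
Suppose $m(\zeta)=1$, and choose $E$ and $G$ as in Section~\ref{s-cone}. By Lemmas~\ref{l-rank} and~\ref{l-G}, the density $H$ on $E$ has rank one a.e. By Proposition~\ref{p-rat}, it is rational. Take a nonzero row of $H$ and clear denominators. This gives a polynomial row vector $p(z)=\sum_ip_iz^i$ such that
$$
H=\frac{p^*p}{\gamma},\qquad \gamma=pGp^* .
$$
Put $Q=q^n$. By~(\ref{ren}), there is a nonzero rational function $\varphi_n$ with
\begin{equation}\label{two}
p(z^Q)M_n(z)=\varphi_n(z)p(z),\qquad \varphi_n(z)\,\varphi_n^*(z)\,\gamma(z)=Q\,\gamma(z^Q).
\end{equation}

Let $a_n$ and $b_n$ be the leading coefficients of $\varphi_n$ at infinity and at zero. The leading coefficient of $\varphi_n^*$ at infinity is $\overline{b_n}$. The functions $\gamma(z)$ and $\gamma(z^Q)$ have the same leading coefficient at infinity. So the second identity in~(\ref{two}) gives
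$$
a_n\overline{b_n}=q^n .
$$

On the other hand, fix $f\in E$ with $p(z)f\not\equiv0$. For $0\le w<Q$, the coefficient of $z^{iQ+w}$ in $p(z^Q)M_n(z)f$ is $p_iR_{n,w}f$. By~(\ref{bounded}), it is bounded uniformly in $n$, $i$ and $w$. This polynomial equals $\varphi_n(z)\,p(z)f$, and $p(z)f$ does not depend on $n$. Hence $a_n$ and $b_n$ are bounded, a contradiction.
\end{proof}

\begin{remark}
{\em Let a primitive substitution of non-constant length have an integer Perron eigenvalue $q$. Its natural tile lengths can be chosen to be integers. Cutting the tiles into unit cells presents its self-similar flow as the unit time suspension over a primitive substitution of length $q$. So these flows have no Lebesgue component of multiplicity one either.}
\end{remark}

\section{The Lebesgue component of odd multiplicity}\label{s-odd}

The standard way to obtain a Lebesgue component is to attach signs to $k$ letters so that the cocycle on sign-odd functions is a multiple of a unitary matrix. This gives a component of multiplicity $k$. We first explain why this method, in its usual form, produces only even numbers.

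\subsection{Can all tiles have the same length?}

\begin{proposition}\label{p-even}
Let $q\ge2$, and let $U(z)$ be a $k\times k$ polynomial matrix in which every row contains exactly $q$ monomials, namely $\pm1,\pm z,\ldots,\pm z^{q-1}$. If $U^*U=qI$ on the circle, then $k$ is even.
\end{proposition}
\begin{proof}
The polynomial $\det U$ has constant modulus on the circle, so $\det U=cz^t$ with $c\in\Z$ and $c^2=q^k$. Its logarithmic derivative gives
$$
t=q^{-1}\int\tr\bigl(U^*\,zU'\bigr)=\frac{k(q-1)}{2}.
$$
If $k$ is odd, then $q$ and $c$ are odd. Modulo $2$, every entry of the sum of the columns of $U$ equals $1+z+\dots+z^{q-1}$. So this polynomial divides $z^t$ over $\mathbb F_2$, which is false.
\end{proof}

We avoid this obstruction by using tiles of several lengths and intermediate configurations with holes. The tiles are cut into unit cells only at the end.

\subsection{Tiles and pieces}

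Fix $k$ tiles with integer lengths $\ell_1,\ldots,\ell_k$, and put $\Delta={\rm diag}(1/\ell_b)$. A {\em piece} is a finite collection of copies of the tiles, placed on $\Z$ without overlaps, each with a sign. Its {\em shape} is the set of covered integers, and its {\em size} is the number of them. We encode a piece by the row vector $P(z)$ whose $b$-th entry is $\sum\pm z^t$, the sum being over the left ends $t$ of the copies of tile $b$. The {\em energy} of a list of pieces is the matrix function $\sum P^*P/{\rm size}(P)$ on the circle. The list of the $k$ tiles themselves has energy $\Delta$. Translating a piece does not change the energy.

We use one operation on lists. Take $n$ pieces $P_1,\ldots,P_n$ of equal size, translated so that they are disjoint. Take an $n\times n$ matrix $W$ with entries $0,\pm1$ and $WW^T=\nu I$. Replace the $P_j$ by the pieces $\sum_jW_{ij}P_j$, $i=1,\ldots,n$. Sizes are multiplied by $\nu$ and $W^TW=\nu I$, so the energy is preserved.

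If $W$ is a Hadamard matrix of order $2$, $4$ or $8$, we say that the pieces are {\em merged}. The $n$ new pieces then differ only in signs, and their shape is the union of the old shapes. For $n=2$ this is the Rudin--Shapiro step. We also use, once, the classical weighing matrix
$$
W_7=\left(\begin{array}{rrrrrrr}
1&0&1&0&1&0&1\\
0&1&1&0&0&1&-1\\
1&1&0&0&-1&-1&0\\
0&0&0&1&1&-1&-1\\
1&0&-1&1&0&1&0\\
0&-1&1&1&-1&0&0\\
1&-1&0&-1&0&0&-1
\end{array}\right),\qquad W_7W_7^T=4I .
$$

\begin{lemma}\label{l-list}
Let $k\ge2$ be even, or let $k\ge43$ be odd. There are $k$ tiles with lengths in $\{1,2,4,8\}$ and a list of $k$ pieces of energy $\Delta$ with the following properties.

\textbf{(a)} Every shape is an interval. For each $\ell$, the number of pieces of size $4\ell$ equals the number of tiles of length $\ell$.

\textbf{(b)} For each tile length $\ell>1$, at least two pieces of size $4\ell$ contain only tiles shorter than $\ell$.

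\textbf{(c)} Some two pieces of size $4$ contain only unit tiles and differ only in signs.
\end{lemma}
\begin{proof}
Merging two unit tiles, and then the two resulting pieces, gives two intervals of size $4$. Such pairs settle the case of even $k$. They also allow us to pass from $k$ to $k+2$. It remains to treat $k=43$.

Take $14$, $13$, $12$ and $4$ tiles of lengths $1$, $2$, $4$ and $8$, respectively. We write $0145$ for the shape $\{0,1,4,5\}$, and so on. In a merge, the notation indicates how the pieces are translated.
\smallskip

{\em Step 1. In this step all positions are measured in units of length $2$.} Place seven tiles of length $2$ consecutively and apply $W_7$. Up to translation, the new shapes are
$$
0246,\quad 0145,\quad 0145,\quad 0123,\quad 0235,\quad 0123,\quad 0136 .
$$
Merge two more tiles of length $2$ into two pieces of shape $04$. Merge one of these with a tile of length $4$ placed at $89$. This gives two pieces of shape $0489$. Now make three merges, according to the partitions
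\begin{align*}
0145\ \sqcup\ (0145+2)&=[0,8),\\
0136\ \sqcup\ (0235+2)&=[0,8),\\
0489\ \sqcup\ (0246+1)\ \sqcup\ (0489+2)\ \sqcup\ (0123+12)&=[0,16).
\end{align*}
In the original units we obtain four intervals of size $16$ and four of size $32$. Two pieces are left over. One is an interval of size $8$. The other is the second piece $04$, whose shape in the original units is $0189$.
\smallskip

{\em Step 2. We return to the original units and fill the hole in $0189$.} Merge two unit tiles into two pieces of shape $03$. Using four tiles of length $2$, make the three merges
$$
01\sqcup(03+2)=0125,\qquad 03\sqcup45=0345,\qquad 01\sqcup34=0134 .
$$
Each of these shapes is now carried by two pieces. Take one more tile of length $4$, of shape $0123$, and merge according to
\begin{align*}
0125\ \sqcup\ (0189+3)\ \sqcup\ (0123+6)\ \sqcup\ (0345+10)&=[0,16),\\
0125\ \sqcup\ (0134+3)&=[0,8),\\
0134\ \sqcup\ (0345+2)&=[0,8).
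\end{align*}
We obtain four intervals of size $16$ and four of size $8$, with nothing left over.
\smallskip

{\em Step 3.} Merge four unit tiles into four intervals of size $4$, and eight unit tiles into eight intervals of size $8$. Merge the four tiles of length $8$ in pairs into intervals of size $16$. Keep the remaining ten tiles of length $4$ unchanged.
\smallskip

The count is as follows.
\begin{center}
\begin{tabular}{|l|cccc|cccc|}
\hline
 & \multicolumn{4}{c|}{tiles used, by length} & \multicolumn{4}{c|}{intervals obtained, by size}\\
 & 1 & 2 & 4 & 8 & 4 & 8 & 16 & 32\\
\hline
Step 1 & 0 & 9 & 1 & 0 & 0 & 1 & 4 & 4\\
Step 2 & 2 & 4 & 1 & 0 & 0 & 4 & 4 & 0\\
Step 3 & 12 & 0 & 10 & 4 & 14 & 8 & 4 & 0\\
\hline
total & 14 & 13 & 12 & 4 & 14 & 13 & 12 & 4\\
\hline
\end{tabular}
\end{center}
This proves \textbf{(a)}. The first two merges of Step~3 give \textbf{(c)}, and \textbf{(b)} for $\ell=2$. The four intervals of size $16$ from Step~1 contain only tiles of length $2$. The intervals of size $32$ contain only tiles of lengths $2$ and $4$. This gives \textbf{(b)} for $\ell=4$ and $\ell=8$.
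\end{proof}

\subsection{From pieces to a substitution}

Translate the pieces of Lemma~\ref{l-list} so that they start at $0$. A {\em rule} is a bijection that assigns to each tile $a$ a piece of size $4\ell_a$. A {\em cell} is a triple $(a,i,\varepsilon)$ with $0\le i<\ell_a$ and $\varepsilon=\pm1$. It stands for position $i$ in a copy of tile $a$ with sign $\varepsilon$. A rule defines a substitution of length $4$ on cells: the image of $(a,i,\varepsilon)$ consists of the cells at positions $4i,\ldots,4i+3$ of the piece assigned to $a$, with signs multiplied by $\varepsilon$.

A composition of $n$ rules is a substitution of length $Q=4^n$. It takes the cells of tile $a$ to a piece of size $Q\ell_a$. Let $U(z)$ be the matrix whose rows encode these pieces. Then
\begin{equation}\label{unit}
U(z)^*\Delta\,U(z)=Q\,\Delta ,\qquad |z|=1 .
\end{equation}
For one rule this says that the energy is $\Delta$. The matrix of a composition is a product of matrices of single rules evaluated at powers of $z$, so the general case follows.

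\begin{theorem}\label{th2}
Let $k\ge2$ be even, or let $k\ge43$ be odd. There is a primitive substitution of constant length whose spectrum consists of a discrete part and a Lebesgue component of multiplicity exactly $k$.
\end{theorem}
\begin{proof}
{\em Choice of the composition.} Forget the signs for a moment. A {\em column} of a substitution is the map sending a cell to the $j$-th cell of its image, for a fixed $j$. A composition of columns of rules is a column of the composed substitution.

Take any two cells. By \textbf{(b)} and \textbf{(c)}, some rule sends each of their tiles to a piece made of shorter tiles, or of unit tiles if the tile has length one. After three such steps both cells have become unit tiles. If these are distinct, apply a rule that assigns to them the two pieces in \textbf{(c)}. Then they have the same image. Identifying pairs of cells one after another, we obtain a composition $\zeta$ with a column that is constant up to sign. Its value is a unit tile $b_0$. This is a coincidence in the sense of Dekking~\cite{D}. Let $Q$ be the length of $\zeta$, and let $U$ be its matrix.
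\smallskip

{\em Primitivity.} Let $S_{ab}$ be the number of copies of tile $b$ in the image of tile $a$. Then $\sum_bS_{ab}\ell_b=Q\ell_a$. The constant terms on the diagonal of~(\ref{unit}) give $\sum_aS_{ab}/\ell_a=Q/\ell_b$. A nonnegative matrix with positive left and right eigenvectors is a direct sum of irreducible blocks. Since the column $b_0$ of $S$ is positive, $S$ is primitive.

The corresponding matrix for the $2k$ signed tiles also has positive left and right eigenvectors. It is similar to $S\oplus U(1)$, and by~(\ref{unit}) the eigenvalues of $U(1)$ have modulus $\sqrt Q$. So $Q$ is its simple and strictly dominant eigenvalue, and this matrix is primitive too. The image of every cell contains $b_0$ with some sign. Hence $\zeta$ is primitive on cells.
\smallskip

{\em Odd functions.} Let $f_b$ be equal to $\varepsilon$ on the cells $(b,0,\varepsilon)$ and to zero on all other cells. Let $f=\sum_bc_bf_b$, with spectral measure $\sigma_f$. Let $U_n$ be the matrix of $\zeta^n$, and let $u_0u_1\cdots$ be the image of the positive tile $a$ under $\zeta^n$. Then $\sum_jf(u_j)z^j=(U_n(z)c)_a$. By unique ergodicity, the measures with densities
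$$
\frac{|(U_n(z)c)_a|^2}{Q^n\ell_a}
$$
converge weakly to $\sigma_f$, for each $a$. By~(\ref{unit}), the sum of these densities over $a$ is the constant $c^*\Delta c$. Thus the spectral matrix of $f_1,\ldots,f_k$ is $\Delta/k$ times Lebesgue measure. In particular, $X$ is infinite.

Every function of a cell that is odd in $\varepsilon$ is a linear combination of shifts of the $f_b$. So $\Sigma$ is absolutely continuous on the odd functions, and its density there has rank~$k$.
\smallskip

{\em Even functions.} Let $f$ be even in $\varepsilon$. If some digit of $w$ in base $Q$ is the index of the constant column, then $R_{n,w}f$ is constant. So $f$ agrees with a function of $w$ alone outside a set of measure at most $(1-1/Q)^n$. A function of $w$ is periodic under $T$. Hence $f$ has discrete spectrum.
\smallskip

Therefore $\Sigma$ has no singular continuous part and $\rank H=k$. The same is true of the lifts of $\Sigma$, which describe the spaces $F_n$. Lemma~\ref{l-rank} completes the proof.
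\end{proof}

\begin{remark}
{\em By Theorems~\ref{th1} and~\ref{th2}, the only values of $m(\zeta)$ whose occurrence is undecided are $3,5,\ldots,41$. We have not tried to minimize the number $43$.}
\end{remark}

\section{Examples}\label{s-ex}

\subsection{The Thue--Morse substitution}

For $a\mapsto ab$, $b\mapsto ba$, the constant function does not contribute to $H$, so $\rank H\le1$. Theorem~\ref{th1} recovers the classical fact that the spectrum is singular. The same argument applies to every primitive substitution of constant length on two letters.

\subsection{The Rudin--Shapiro substitution}

Take two unit tiles and merge them once. On the odd functions we obtain
$$
M(z)=\begin{pmatrix}1&z\\1&-z\end{pmatrix},\qquad G=I,\qquad H=\tfrac12I .
$$
This block is irreducible, and $H$ maximizes $\det K$ already under the single constraint $\tr K=1$, in agreement with Proposition~\ref{p-sdp}.

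The example also shows where the proof of Theorem~\ref{th1} needs rank one. Each row of $M_n(z)$ has bounded coefficients and squared norm $2^n$ on the circle. Its first and last coefficients are orthogonal vectors, so they contribute nothing to the squared norm at the extreme frequency. Nonzero scalars cannot be orthogonal. Thus the multiplicity two of this substitution is the smallest positive value possible.

\end{document}
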